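\documentclass[12pt]{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\SB}{\operatorname{SB}}
\newcommand{\SK}{\operatorname{SK}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ed}{\operatorname{ed}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\gSL}{\operatorname{\mathbf{SL}}}
\newcommand{\gGL}{\operatorname{\mathbf{GL}}}
\newcommand{\gPGL}{\operatorname{\mathbf{PGL}}}
\newcommand{\pr}{\mathit{pr}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
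\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\gm}{\mathbb{G}_m}

\title[Stable birational classification]
{Stable birational classification of\\ simply connected groups of inner type $\mathsf A$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Let $G$ be a product of special linear groups of central simple algebras over a field.
We classify such groups up to stable birational isomorphism, modulo the factors given by algebras of prime degree.
We also show that the essential dimension of $\SK_1(A)^N$ grows linearly with $N$ if the index of $A$ is not square-free.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $F$ be a field.
Two varieties $X$ and $X'$ over $F$ are \emph{stably birational} if $X\times\A^n$ and $X'\times\A^{n'}$ are birationally isomorphic for some $n$ and $n'$.
We are interested in the classification of the varieties of algebraic groups with respect to this relation.

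For tori, the answer is classical.
The stable birational class of a torus is described by the Picard module of a smooth compactification, taken up to permutation summands (see \cite{CTS77} and \cite{Vos98}).
Nothing of this kind is available for semisimple groups, where the work has been concentrated on the question whether a given group is rational.

The basic semisimple case is that of a simply connected group of \emph{inner type $\mathsf A$}, that is, of a product
\begin{equation}\label{product}
G=\gSL_1(A_1)\times\dots\times\gSL_1(A_r),
\end{equation}
where the $A_i$ are central simple $F$-algebras.
By a theorem of V.~Voskresenski\u\i, the group of $R$-equivalence classes in $\gSL_1(A)$ is the reduced Whitehead group $\SK_1(A)$.
It is trivial if the index of $A$ is square-free \cite{Wang50}, but not in general \cite{Pla76}.
A.~Suslin conjectured that for every $A$ whose index is not square-free, $\SK_1(A_L)\ne0$ for some field extension $L/F$.
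This was proved by A.~Merkurjev for index divisible by $4$ in \cite{Mer93} and \cite{Mer06}.
The general case is the subject of the preprints \cite{MerPre} and \cite{SC26}.

Suslin's conjecture tells which groups \eqref{product} are $R$-trivial over all extensions of $F$; it remains to compare the other groups with each other.
A model is given by Amitsur's theorem \cite{Ami55}: two Severi--Brauer varieties are stably birational if and only if the algebras generate the same subgroup of the Brauer group $\Br(F)$.
For a single factor of prime power index, the analogous necessary condition can be deduced from Suslin's conjecture and the results of C.~De Clercq \cite{DeC11} on generalized Severi--Brauer varieties.
That argument sees only the class of fields over which the group becomes $R$-trivial.
In particular, it does not distinguish $G$ from $G\times G$.

Let us call a subgroup $C\subset\Br(F)$ \emph{large} if, for some prime $p$, it is a cyclic $p$-group whose generators have index divisible by $p^2$.
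Let $\Lambda(F)$ be the free abelian group on the symbols $[C]$ of all large subgroups.
For $G$ as in \eqref{product}, we set
\[
\delta(G)=\sum_{i=1}^r\ \sum_{p^2\mid\ind A_i}[C_{i,p}]\in\Lambda(F),
\]
where $C_{i,p}$ is generated by the $p$-primary component of the class of $A_i$.
Here is the classification (see Theorem \ref{main}):

\begin{theorem}\label{intro main}
Let $G$ and $G'$ be simply connected groups of inner type $\mathsf A$ over a field $F$.

\noindent {\rm 1)} If $G$ and $G'$ are stably birational, then $\delta(G)=\delta(G')$.

\noindent {\rm 2)} We have $\delta(G)=\delta(G')$ if and only if $G\times H$ and $G'\times H'$ are stably birational for some products $H$ and $H'$ of groups $\gSL_1(D)$ with $D$ of prime degree.

\noindent {\rm 3)} Suppose that no primary component of the algebras defining $G$ and $G'$ has index equal to a prime $p\geq5$.
Then $G$ and $G'$ are stably birational if and only if $\delta(G)=\delta(G')$.
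\end{theorem}

Thus the groups $\gSL_1(A)$, one for every large subgroup, generate a free commutative monoid of stable birational classes.
Severi--Brauer varieties behave in the opposite way: $X\times X$ is stably birational to $X$.
We do not decide whether $\gSL_1(D)$ is stably rational for $D$ of prime degree $p\geq5$; this is the reason for the restriction in part 3).

The multiplicities in $\delta(G)$ are detected by essential dimension (see Theorem \ref{growth}):

\begin{theorem}\label{intro growth}
Let $A$ be a central simple algebra whose index is divisible by the square of a prime $p$.
For every $N\geq1$, the essential dimension of the functor $L\mapsto\SK_1(A_L)^N$ is at least $N(p^2-1)$.
\end{theorem}

For $N=1$ this contains the nonvanishing predicted by Suslin, for which we claim no novelty.
The proof uses the computation of the Chow ring of $\gSL_1(D)$ for $D$ of prime degree by N.~Karpenko and A.~Merkurjev \cite{KM18}, and their device of discarding the cycles on which the index of the algebra drops.
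The idea of applying this Chow ring to $\SK_1$ in index $p^2$ goes back to \cite{MerPre}.
The results of \cite{MerPre} and \cite{SC26} are not used below.

The characteristic of $F$ is arbitrary.
Over a finite field all the groups \eqref{product} are split and rational, so we assume that $F$ is infinite.

\section{$R$-equivalence}

Let $G$ be a (connected) reductive group over $F$ and $L/F$ a field extension.
Two points of $G(L)$ are \emph{$R$-equivalent} if they are the values at $0$ and $1$ of a rational map $\A^1_L\dashrightarrow G_L$.
The points $R$-equivalent to the identity form a normal subgroup, and the equivalence classes are its cosets.
We consider
\[
\Pi_G:L\mapsto G(L)/R
\]
as a functor from the field extensions of $F$ to \emph{sets}.
Clearly, $\Pi_{G\times G'}=\Pi_G\times\Pi_{G'}$.

The following fact is well known (cf.\ \cite[Proposition 11]{CTS77}).

\begin{lemma}\label{invariance}
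If two reductive groups $G$ and $G'$ are stably birational, then $\Pi_G\simeq\Pi_{G'}$.
\end{lemma}

\begin{proof}
The functor $\Pi_{\gm}$ is trivial, so we may assume that $G$ and $G'$ have a common dense open subvariety $U$.
The variety $G$ is unirational \cite[Theorem 18.2]{Bor91}.
The image of the $L$-points under a unirational parametrization is dense in $G_L$ and lies in one $R$-equivalence class.
By translation, every class is dense and therefore meets $U(L)$.
Two points of $U(L)$ are $R$-equivalent in $G$ if and only if they are the values at $0$ and $1$ of a rational map $\A^1_L\dashrightarrow U_L$.
Hence $\Pi_G$ depends only on $U$.
\end{proof}

Let $G=\gSL_1(A)$.
By Voskresenski\u\i's theorem \cite[\S18.2]{Vos98}, a point of $G(L)$ is $R$-equivalent to the identity if and only if it is a product of commutators in $A_L^\times$.
In other words, $\Pi_G(L)=\SK_1(A_L)$.
By Wang's theorem \cite{Wang50}, this functor is trivial if $A$ has prime degree.

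Let $\Phi$ be a functor from the field extensions of $F$ to sets.
Its \emph{essential dimension} $\ed(\Phi)$ is the least $d$ such that for every $L$, every element of $\Phi(L)$ comes from an intermediate field of $L/F$ of transcendence degree at most $d$ over $F$ (see \cite{BF03}).
It does not increase under extensions of the base field.
Directly from the definition,
\begin{equation}\label{edbounds}
\ed(\Pi_G)\leq\dim G\quad\text{and}\quad\ed(\Pi_G)\leq\ed(\Pi_{G}\times\Pi_{G'})
\end{equation}
for all reductive groups $G$ and $G'$.

\section{Some birational isomorphisms}

Let $A$ be a central simple $F$-algebra.
We write $\langle A\rangle$ for the subgroup of $\Br(F)$ generated by the class of $A$.
The group $\Nrd(A^\times)$ is generated by the norms from the finite field extensions splitting $A$ (see \cite[\S2.6]{GS06}).
It follows that it depends only on $\langle A\rangle$.

\begin{lemma}\label{exchange}
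Let
\[
1\to S\to H\xrightarrow{\chi}\gm\to1\quad\text{and}\quad 1\to S'\to H'\xrightarrow{\chi'}\gm\to1
\]
be exact sequences of reductive groups such that $\chi(H(L))=\chi'(H'(L))$ for all field extensions $L/F$.
Then $H\times S'$ is birational to $H'\times S$.
\end{lemma}

\begin{proof}
The fiber product $H\times_{\gm}H'$ is an $S'$-torsor over $H$ and an $S$-torsor over $H'$.
By assumption, the generic fibers of both torsors have rational points.
\end{proof}

\begin{corollary}\label{samegroup}
If $\langle A\rangle=\langle B\rangle$, then $\gSL_1(A)\times\A^{\dim B}$ is birational to $\gSL_1(B)\times\A^{\dim A}$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{exchange} to the reduced norms of $\gGL_1(A)$ and $\gGL_1(B)$.
\end{proof}

\begin{proposition}\label{primary}
If $A$ and $B$ have coprime degrees, then $\gSL_1(A\otimes B)$ is stably birational to $\gSL_1(A)\times\gSL_1(B)$.
\end{proposition}

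\begin{proof}
Let $a$ and $b$ be the degrees.
Let $H$ be the subgroup of $\gGL_1(A)\times\gGL_1(B)$ given by $\Nrd(x)=\Nrd(y)$ and let $\chi:H\to\gm$ be this common value.
The kernel of $\chi$ is $\gSL_1(A)\times\gSL_1(B)$.
We claim that for every $L/F$,
\[
\chi(H(L))=\Nrd(A_L^\times)\cap\Nrd(B_L^\times)=\Nrd\bigl((A\otimes B)_L^\times\bigr).
\]
Indeed, a splitting field of $A\otimes B$ splits both $A$ and $B$, so the right-hand side is contained in the intersection.
If $c$ is in the intersection, then $c^b$ and $c^a$ are reduced norms from $A\otimes B$, hence so is $c$.

In view of Lemma \ref{exchange}, applied with $H'=\gGL_1(A\otimes B)$, it remains to show that $H$ is stably rational.
Consider the subvariety $Z$ of $\gGL_1(A)\times\gGL_1(B)\times\gm^2$ given by
\[
s^a\Nrd(x)=t^b\Nrd(y).
\]
The map $(x,y,s,t)\mapsto(sx,ty,s,t)$ is an isomorphism $Z\simeq H\times\gm^2$.
On the other hand, the character $s^at^{-b}$ is part of a basis of the character group of $\gm^2$, so that $Z\simeq\gGL_1(A)\times\gGL_1(B)\times\gm$.
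\end{proof}

For a central simple algebra $D$ and $m\geq1$, write $\gSL_m(D)$ for $\gSL_1(M_m(D))$.
Let $m\geq2$ and let $V_m$ be the open subvariety of the affine space $D^m$ consisting of the columns $v$ with trivial right annihilator in $D$.
The stabilizer $S_m\subset\gSL_m(D)$ of the first basis column is the semidirect product of a vector group and $\gSL_{m-1}(D)$, the latter embedded as a diagonal block.

\begin{lemma}\label{column}
The morphism $\gSL_m(D)\to V_m$ taking a matrix to its first column is smooth.
Its fiber over any point $v\in V_m$ is the translate of $(S_m)_{F(v)}$ by an $F(v)$-point of $\gSL_m(D)$.
\end{lemma}

\begin{proof}
Let $L/F$ be a field extension and $v\in V_m(L)$.
As $D_L$ is simple, the submodule $vD_L\subset D_L^m$ has a complement, which is free by dimension count.
So $v$ is the first column of an invertible matrix $g$.
We have $\Nrd(g)\in\Nrd(D_L^\times)$, and multiplying the last column by an element of $D_L^\times$, we can make $\Nrd(g)=1$.
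Thus $\gSL_m(D)(L)$ is transitive on $V_m(L)$ for every $L$.
Both statements follow since $S_m$ is smooth.
\end{proof}

\begin{corollary}\label{matrix}
The group $\gSL_m(D)$ is birational to $\gSL_1(D)\times\A^{(m^2-1)\dim D}$. \qed
\end{corollary}

\section{Large subgroups of the Brauer group}

Let $A$ be a central simple $F$-algebra and $d$ a divisor of its degree.
Let $\SB_d(A)$ be the generalized Severi--Brauer variety of right ideals of reduced dimension $d$ in $A$.
It is smooth and projective, and it has a point over a field $L$ if and only if $\ind A_L$ divides $d$.
In this section we write Brauer classes additively.
By the index reduction formula of \cite{MPW96}, for $L=F(\SB_d(A))$ and every $B\in\Br(F)$ we have
\begin{equation}\label{reduction}
\ind B_L=\gcd_{i\in\Z}\Bigl(\frac{d}{\gcd(d,i)}\cdot\ind(B+iA)\Bigr).
\end{equation}
Recall that all generators of a cyclic subgroup of $\Br(F)$ have the same index.

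\begin{lemma}\label{index}
Let $A$ be a central division algebra of degree a power of a prime $p$, let $d$ be a divisor of $\deg A$ and $L=F(\SB_d(A))$.

\noindent {\rm 1)} $\ind A_L=d$.

\noindent {\rm 2)} A $p$-primary class $B\in\Br(F)$ is split by $L$ if and only if $B\in\langle dA\rangle$.

\noindent {\rm 3)} If the order of $B$ is prime to $p$, then $\ind B_L=\ind B$.

\noindent {\rm 4)} Let $d=p$ and let $B$ be a $p$-primary class of index at least $p^2$ such that $\langle pB\rangle=\langle pA\rangle$ and $\langle B\rangle\ne\langle A\rangle$.
Then $\ind B_L\geq p^2$.
\end{lemma}

\begin{proof}
For $p$-primary $B$ all the terms in \eqref{reduction} are powers of $p$, and the greatest common divisor is the minimum.

1) Let $B=A$.
If $p\mid i$, then $\ind(B+iA)=\deg A\geq d$.
If $p\nmid i$, the term is divisible by $d$, and for $i=-1$ it is equal to $d$.

2) A term is equal to $1$ if and only if $d\mid i$ and $B=-iA$.

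3) Every term is divisible by $\ind B$, with equality for $i=0$.

4) If $p\nmid i$, then $B+iA\ne0$, so the term is at least $p^2$.
If $p\mid i$, then $iA\in\langle pB\rangle$, hence $B+iA$ generates $\langle B\rangle$ and has index at least $p^2$.
\end{proof}

For a field extension $L/F$ and a subgroup $C\subset\Br(F)$, let $C_L$ be the image of $C$ in $\Br(L)$.
We define a homomorphism $\Lambda(F)\to\Lambda(L)$, $\delta\mapsto\delta_L$, by
\[
[C]_L=\begin{cases}[C_L],&\text{if $C_L$ is large;}\\0,&\text{otherwise.}\end{cases}
\]
These maps are compatible with towers of fields, and $\delta(G_L)=\delta(G)_L$ for every group $G$ as in \eqref{product}.
Different large subgroups may have the same image over $L$, so their coefficients may cancel.
Nevertheless, a single term can always be isolated.

\begin{proposition}\label{isolate}
Let $\delta\in\Lambda(F)$ be a nonzero element.
Then there are a field extension $L/F$, a prime $p$, a central division $L$-algebra $A$ of degree $p^2$ and an integer $m\ne0$ such that $\delta_L=m[\langle A\rangle]$.
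\end{proposition}

\begin{proof}
Write $\delta=\sum_{C\in\Sigma}m_C[C]$ with all $m_C\ne0$.
Choose $p$ such that $\Sigma$ contains a $p$-group.
We can split the members of $\Sigma$ of order prime to $p$ by function fields of Severi--Brauer varieties.
By Lemma \ref{index}(3), this preserves the indices of all $p$-primary classes and, in particular, is injective on them.
So we may assume that $\Sigma$ consists of $p$-groups.
We proceed by induction on $|\Sigma|$.

\medskip

\noindent\emph{Case 1}: $\Sigma$ is totally ordered by inclusion (for example, $|\Sigma|=1$).
Let $C$ be the greatest member of $\Sigma$, $B$ a division algebra generating $C$ and $L=F(\SB_{p^2}(B))$.
By Lemma \ref{index}(1), $B_L$ is Brauer equivalent to a division algebra $A$ of degree $p^2$.
The class $pA$ is represented by the $p$-th exterior power of $A$, an algebra of degree $\binom{p^2}{p}$.
This number is not divisible by $p^2$, hence $\ind(pA)\leq p$.
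The other members of $\Sigma$ are contained in $pC$, so they are not large over $L$.
Therefore $\delta_L=m_C[\langle A\rangle]$.

\medskip

\noindent\emph{Case 2}: There are $C\ne C'$ in $\Sigma$ with $pC=pC'$.
Let $B$ be a division algebra generating $C$ and $L=F(\SB_p(B))$.
By Lemma \ref{index}(1) and (4), $C_L$ is not large and $C'_L$ is large.
Suppose that $C''_L=C'_L$ for some $C''\in\Sigma$.
By Lemma \ref{index}(2),
\[
C''+pC'=C''+pC=C'+pC=C'.
\]
Every proper subgroup of $C'$ is contained in $pC'$, hence $C''=C'$.
It follows that $[C'_L]$ occurs in $\delta_L$ with the coefficient $m_{C'}\ne0$.
As $\delta_L$ has fewer terms than $\delta$, the induction hypothesis applies.

\medskip

\noindent\emph{Case 3}: $|\Sigma|\geq2$ and the groups $pC$ for $C\in\Sigma$ are pairwise distinct.
Let $V\subset\Br(F)$ be the finite subgroup generated by the members of $\Sigma$.
For a character $\lambda:V\to\mathbb C^\times$, let $\varphi(\lambda)$ be the sum of the $m_C$ over all $C\in\Sigma$ such that $\lambda$ is nontrivial on $pC$.
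Take $C_0\in\Sigma$ of maximal order and a generator $v$ of $pC_0$.
By assumption, $v\ne0$ and $v\notin pC$ for $C\ne C_0$.
The orthogonality of characters gives
\[
\sum_\lambda\varphi(\lambda)\lambda(v)=\sum_{C\in\Sigma}m_C\Bigl(\sum_\lambda\lambda(v)-\sum_{\lambda|_{pC}=1}\lambda(v)\Bigr)=-m_{C_0}\cdot|V/pC_0|\ne0.
\]
So there is a $\lambda$ with $\varphi(\lambda)\ne0$.
Applying Lemma \ref{index}(2) repeatedly with $d=1$, we find an extension $L/F$ such that the kernel of $V\to\Br(L)$ is the kernel of $\lambda$.
Then $V_L$ is a cyclic $p$-group.
All its subgroups of order at least $p^2$ are large, and the sum of their coefficients in $\delta_L$ is $\varphi(\lambda)$.
Thus $\delta_L\ne0$, and Case 1 applies to $\delta_L$.
\end{proof}

\section{The class $h$}

Fix a prime $p$.
We write $\Ch(X)$ for the Chow group $\CH(X)/p\CH(X)$.

Let $X$ be a smooth variety.
The Brown--Gersten--Quillen spectral sequence of $X$ starts with the $K$-cohomology groups $E_2^{s,t}=A^s(X,K_{-t})$, and $E_2^{s,-s}=\CH^s(X)$.
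By \cite[Theorem 3.4]{Mer10}, a differential $d_r$ ending on the diagonal $s+t=0$ vanishes after localization at $p$ unless $p-1$ divides $r-1$.
So, after localization, $E_p^{1,-2}=E_2^{1,-2}$ and $E_p^{p+1,-p-1}=E_2^{p+1,-p-1}$, and $d_p$ yields a homomorphism
\[
\partial:A^1(X,K_2)\to\Ch^{p+1}(X).
\]
Starting from $E_2$, the spectral sequence coincides with the Zariski descent spectral sequence of $K$-theory (see \cite{Gil81} and \cite{GS99}).
Hence $\partial$ commutes with field extensions and with the pull-backs along all morphisms of smooth varieties.

Let $A$ be a central simple algebra of degree at least $2$ and $G=\gSL_1(A)$.
We need the following facts from \cite[Part II, \S\S7 and 9]{GMS03}.
The group $A^1(G,K_2)$ is infinite cyclic and has a canonical generator $q$, compatible with field extensions and with the block embeddings $\gSL_{m-1}(D)\subset\gSL_m(D)$.
The pull-back of $q$ under the multiplication $G\times G\to G$ is $\pr_1^*(q)+\pr_2^*(q)$.
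Following \cite{KM18}, where the degree is $p$, we set
\[
h=\partial(q)\in\Ch^{p+1}(G).
\]
The class $h$ is compatible with field extensions and block embeddings as well.

\begin{lemma}\label{additive}
For every smooth variety $X$, the map $G(X)\to\Ch^{p+1}(X)$, $f\mapsto f^*(h)$, is a group homomorphism.
In particular, $h$ is invariant under translations by rational points of $G$.
\end{lemma}

\begin{proof}
The pull-back of $h$ under the multiplication is $h\times1+1\times h$, and its pull-back under a constant morphism is zero.
\end{proof}

If $A$ is split, then $\CH(G)=\Z$ (see \cite[\S2]{Sus91}), so $h=0$.
For division algebras of degree $p$ we have the following result, valid over every field.

\begin{theorem}[{Karpenko and Merkurjev, \cite[Theorem 1.2]{KM18}}]\label{KM}
Let $D$ be a central division algebra of degree $p$.
Then $1,h,\dots,h^{p-1}$ is a basis of the $\F_p$-vector space $\Ch(\gSL_1(D))$.
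\end{theorem}

The group $P=\gPGL_1(A)$ is the complement of the hypersurface $\Nrd=0$ in the projective space $\P(A)$.
The commutator $(x,y)\mapsto xyx^{-1}y^{-1}$ defines a morphism $\kappa:P\times P\to G$.

\begin{lemma}\label{commutator}
If $\deg A=p^2$, then $\kappa^*(h)=0$.
\end{lemma}

\begin{proof}
Set $n=p^2$ and let $H_1$ and $H_2$ be the hyperplane classes on $\P(A)\times\P(A)$.
The class $\kappa^*(h)$ is the restriction to $P\times P$ of $f(H_1,H_2)$ for a homogeneous polynomial $f$ of degree $p+1$ over $\F_p$.
We show that $f=0$.
To do so, we may extend scalars and assume that $A=M_n(F)$.
Then $h=0$, so $f(H_1,H_2)$ is a sum of classes supported on $\Delta\times\P(A)$ and on $\P(A)\times\Delta$, where $\Delta$ is the variety of degenerate matrices.
Since $p+1<n$, it suffices to check that these classes are divisible by $H_1^n$ and by $H_2^n$ respectively.
By symmetry, we consider the first kind only.

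Let
\[
I\subset\P(A)\times\P(A)\times\P^{n-1}
\]
be the variety of the triples $(x,y,\ell)$ with $x\ell=0$.
Every point of $\Delta\times\P(A)$ lifts to a point of $I$ with the same residue field, hence $\Ch(I)$ surjects onto $\Ch(\Delta\times\P(A))$.
The projection $(x,y,\ell)\mapsto(y,\ell)$ makes $I$ a projective subbundle of the trivial bundle with fiber $\P(A)$.
Therefore every class on $I$ is the restriction of a class on the ambient product, and its push-forward to this product is divisible by $[I]$.
Finally, $I$ has codimension $n$ and is given by $n$ bilinear equations in $x$ and $\ell$.
So, for the hyperplane class $H_3$ of $\P^{n-1}$,
\[
[I]=(H_1+H_3)^n=H_1^n+H_3^n=H_1^n
\]
modulo $p$.
The projection formula completes the proof.
\end{proof}

\section{Cycles on powers of $\gSL_1(A)$}

We start with a standard lemma.

\begin{lemma}\label{fibration}
Let $f:X\to B$ be a smooth morphism of smooth varieties.
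Let $a_1,\dots,a_k\in\Ch(X)$ be homogeneous classes whose restrictions span $\Ch(X_b)$ for every point $b\in B$.
Then $\Ch(X)=\sum_j a_j\cdot f^*\Ch(B)$.
\end{lemma}

\begin{proof}
Let $Z\subset X$ be a closed subvariety, $b$ the image of its generic point and $B'$ the closure of $b$.
We show by induction on $\dim B'$ that $[Z]$ belongs to the right-hand side.
Write $[Z_b]=\sum n_j\cdot a_j|_{X_b}$.
The class
\[
[Z]-\sum n_j\cdot a_j\cap[f^{-1}(B')]\in\Ch(f^{-1}(B'))
\]
vanishes on the generic fiber $X_b$ (see \cite[\S8.1]{Ful98} for the cap product).
Hence it is represented by a cycle lying over a proper closed subset of $B'$, and the induction hypothesis applies to the components of this cycle.
\end{proof}

\begin{proposition}\label{span}
Let $D$ be a central simple algebra of degree $p$.
For every $m\geq1$, the group $\Ch(\gSL_m(D))$ is spanned by the powers of $h$.
\end{proposition}

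\begin{proof}
We use induction on $m$, for all fields at once.
For $m=1$, either $D$ is split or Theorem \ref{KM} applies.
Let $m\geq2$ and consider the morphism $\gSL_m(D)\to V_m$ of Lemma \ref{column}.
A translation identifies the fiber over a point $v$ with $(S_m)_{F(v)}$, and by homotopy invariance, the restriction
\[
\Ch\bigl((S_m)_{F(v)}\bigr)\to\Ch\bigl(\gSL_{m-1}(D_{F(v)})\bigr)
\]
is an isomorphism.
By Lemma \ref{additive}, the composite takes the restriction of $h$ to $h$.
So the powers of $h$ span the Chow group of every fiber.
As $V_m$ is open in an affine space, $\Ch(V_m)=\F_p$, and we conclude by Lemma \ref{fibration}.
\end{proof}

In the rest of this section, $A$ is a central \emph{division} algebra of degree $p^2$, $G=\gSL_1(A)$ and $Y=\SB_p(A)$.
Let $N\geq1$ and let $h_1,\dots,h_N\in\Ch^{p+1}(G^N)$ be the pull-backs of $h$ under the projections.

\begin{proposition}\label{negligible}
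The push-forward homomorphism $\Ch(G^N\times Y)\to\Ch(G^N)$ is zero.
\end{proposition}

\begin{proof}
Consider the tower of projections
\[
G^N\times Y\to G^{N-1}\times Y\to\dots\to Y.
\]
Every fiber of each of them is of the form $G_E$ for a field $E$ with $Y(E)\ne\emptyset$.
For such a field, $A_E\simeq M_p(D)$ with $D$ of degree $p$.
By Proposition \ref{span} and Lemma \ref{fibration}, $\Ch(G^N\times Y)$ is spanned by the classes $\mu\times[Z]$, where $\mu$ is a monomial in $h_1,\dots,h_N$ and $Z\subset Y$ is a closed subvariety.
The push-forward of this class is zero if $\dim Z>0$, and it is $\deg(Z)\mu$ if $Z$ is a closed point.
In the latter case the index of $A$ drops over $F(Z)$, hence $\deg(Z)$ is divisible by $p$.
\end{proof}

\begin{corollary}\label{boundary}
Let $X$ be a projective variety and $Z\subset G^N\times X$ a closed subvariety such that $A_{F(Z)}$ is not a division algebra.
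Then the push-forward of $[Z]$ is zero in $\Ch(G^N)$.
\end{corollary}

\begin{proof}
The variety $Y$ has a point over $F(Z)$.
So there is a closed subvariety of $G^N\times X\times Y$ projecting birationally onto $Z$.
The projection $G^N\times X\times Y\to G^N$ factors through $G^N\times Y$.
\end{proof}

\begin{lemma}\label{nonzero}
The class $\alpha=(h_1\cdots h_N)^{p-1}\in\Ch^{N(p^2-1)}(G^N)$ is nonzero.
\end{lemma}

\begin{proof}
Let $E=F(Y)$.
By Lemma \ref{index}(1), $A_E\simeq M_p(D)$ for a division algebra $D$ of degree $p$.
Let $S=\gSL_1(D)\subset G_E$ be a diagonal block.
It is enough to prove that the restriction $h^{p-1}\times\dots\times h^{p-1}$ of $\alpha$ is nonzero in $\Ch_0(S^N)$.

Let $\overline S$ be the closure of $S$ in $\P(D\oplus E)$.
Over the residue field of any point of $\overline S{}^N\setminus S^N$, the algebra $D$ has a nonzero element of reduced norm $0$ and is therefore split.
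So the degrees of the closed points in this complement are divisible by $p$.
By the localization sequence, the degree is a well-defined homomorphism $\Ch_0(S^N)\to\F_p$.
For $N=1$ it is nonzero as $S$ has a rational point, and $\Ch_0(S)$ is spanned by $h^{p-1}$ by Theorem \ref{KM}.
Hence $\deg(h^{p-1})\ne0$, and the degree of our class is $\deg(h^{p-1})^N\ne0$.
\end{proof}

\section{Essential dimension of $\SK_1$}

\begin{theorem}\label{growth}
Let $A$ be a central simple algebra whose index is divisible by $p^2$ and $G=\gSL_1(A)$.
Then for every $N\geq1$,
\[
\ed(\Pi_{G^N})\geq N(p^2-1).
\]
\end{theorem}

\begin{proof}
By Lemma \ref{index}(3) and (1), there is a field extension over which the index of $A$ is equal to $p^2$.
By Corollary \ref{samegroup} and Lemma \ref{invariance}, the functor $\Pi_G$ depends only on the Brauer class of $A$.
So we may assume that $A$ is a division algebra of degree $p^2$.

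Let $K=F(G^N)$ and let $\xi\in G^N(K)$ be the generic point.
Suppose that the inequality fails.
Then $\xi$ is $R$-equivalent over $K$ to a point $\eta\in G^N(K)$ defined over a subfield of transcendence degree less than $N(p^2-1)$.
Let $Z\subset G^N$ be the closure of the image of $\eta:\Spec K\to G^N$.
We have
\begin{equation}\label{small}
\dim Z<N(p^2-1).
\end{equation}

By Voskresenski\u\i's theorem, there is a $k$ such that each of the $N$ components of $\eta^{-1}\xi$ is a product of $k$ commutators in $A_K^\times$.
Set $P=\gPGL_1(A)$ and $W=(P\times P)^{kN}$, and let $c:W\to G^N$ be the morphism whose $i$-th component is $\prod_{j=1}^k\kappa(x_{ij},y_{ij})$.
Then $\xi=\eta\cdot c(w)$ for some $w\in W(K)$.

Let $\Gamma\subset G^N\times W$ be the closure of the point $(\xi,w)$.
The projection $\pr:G^N\times W\to G^N$ maps $\Gamma$ birationally to $G^N$.
On the other hand, the morphism
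\[
\psi:G^N\times W\to G^N,\quad(g,u)\mapsto g\cdot c(u)^{-1},
\]
maps $\Gamma$ into $Z$.
Note that $\psi$ is flat, because it differs from $\pr$ by an automorphism of $G^N\times W$.
By Lemmas \ref{additive} and \ref{commutator}, $\psi^*(h_i)=\pr^*(h_i)$ for all $i$.
Hence
\begin{equation}\label{equal}
\psi^*(\alpha)=\pr^*(\alpha)
\end{equation}
for the class $\alpha$ of Lemma \ref{nonzero}.

Represent $\alpha$ by a cycle with support $T$ of codimension $N(p^2-1)$.
By \eqref{small}, the morphism $Z\times T\to G^N$, $(z,t)\mapsto zt^{-1}$, is not dominant.
As $G^N(F)$ is dense in $G^N$, there is a rational point $g$ with $gT\cap Z=\emptyset$.
By Lemma \ref{additive}, the translated cycle still represents $\alpha$, and its inverse image under $\psi$ does not meet $\Gamma$.
In view of \eqref{equal}, we get
\[
\pr^*(\alpha)\cdot[\Gamma]=0\quad\text{in }\Ch(G^N\times W).
\]

Let $\overline W=(\P(A)\times\P(A))^{kN}$, let $\overline\Gamma$ be the closure of $\Gamma$ in $G^N\times\overline W$, and let $\pi:G^N\times\overline W\to G^N$ be the projection.
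By the localization sequence, the class $\pi^*(\alpha)\cdot[\overline\Gamma]$ is represented by a cycle on $G^N\times(\overline W\setminus W)$.
Over the function field of every component of this cycle, $A$ has a nonzero element of reduced norm $0$.
Therefore, by the projection formula and Corollary \ref{boundary},
\[
\alpha=\alpha\cdot\pi_*[\overline\Gamma]=\pi_*\bigl(\pi^*(\alpha)\cdot[\overline\Gamma]\bigr)=0.
\]
This contradicts Lemma \ref{nonzero}.
\end{proof}

\section{Classification of groups of inner type $\mathsf A$}

We say that a group is \emph{of prime type} if it is a (possibly empty) product of groups $\gSL_1(D)$, where the algebras $D$ have prime degrees.

\begin{theorem}\label{main}
Let $G$ and $G'$ be simply connected groups of inner type $\mathsf A$ over $F$.
The following conditions are equivalent.

\noindent {\rm 1)} $\delta(G)=\delta(G')$.

\noindent {\rm 2)} There are groups $H$ and $H'$ of prime type such that $G\times H$ and $G'\times H'$ are stably birational.

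\noindent {\rm 3)} The functors $\Pi_G$ and $\Pi_{G'}$ are isomorphic.

If no primary component of the algebras defining $G$ and $G'$ has index equal to a prime $p\geq5$, these conditions hold if and only if $G$ and $G'$ are stably birational.
\end{theorem}

\begin{proof}
$1)\Rightarrow2)$.
For every large subgroup $C$ choose a division algebra $A_C$ generating it.
Write $\delta(G)=\delta(G')=\sum m_C[C]$ and set $G_1=\prod\gSL_1(A_C)^{m_C}$.
By Proposition \ref{primary} and Corollary \ref{samegroup}, $G$ is stably birational to $G_1\times G_0$, where $G_0$ is the group of prime type given by the primary components of prime index.
Similarly, $G'$ is stably birational to $G_1\times G'_0$.
We take $H=G'_0$ and $H'=G_0$.

Under the additional assumption, the simple factors of $G_0$ and $G'_0$ have rank at most $2$.
Such groups are rational, because the variety of maximal tori is rational and so are all tori of dimension at most $2$ (see \cite{Vos98}).
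In this case $G$ and $G'$ are stably birational.
Conversely, stably birational groups satisfy 2).

\medskip

$2)\Rightarrow3)$.
By Wang's theorem, $\Pi_H$ and $\Pi_{H'}$ are trivial, so Lemma \ref{invariance} applies.

\medskip

$3)\Rightarrow1)$.
Suppose that $\delta(G)\ne\delta(G')$.
Condition 3) is preserved by extensions of the base field.
By Proposition \ref{isolate}, we may therefore assume that
\[
\delta(G)=\delta(G')+m[\langle A\rangle],
\]
where $A$ is a division algebra of degree $p^2$ and $m\ne0$.
By symmetry, we may assume that $m>0$.
Let $S=\gSL_1(A)$.
The implication $1)\Rightarrow3)$ has been proved already; applied to $G$ and $G'\times S^m$, it gives
\[
\Pi_{G'}\simeq\Pi_G\simeq\Pi_{G'}\times\Pi_{S^m}.
\]
Iterating, we get $\Pi_{G'}\simeq\Pi_{G'}\times\Pi_{S^{mj}}$ for every $j\geq1$.
By \eqref{edbounds} and Theorem \ref{growth},
\[
\dim G'\geq\ed(\Pi_{G'})\geq\ed(\Pi_{S^{mj}})\geq mj(p^2-1)
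\]
for all $j$, which is impossible.
\end{proof}

\begin{remark}
The last part of the proof works without change if both functors are multiplied by $\Pi_M$ for an arbitrary reductive group $M$.
Thus, if $G\times M$ and $G'\times M$ are stably birational, then $\delta(G)=\delta(G')$.
\end{remark}

For simple groups we obtain an analogue of Amitsur's theorem.
In the isotropic case no stabilization is needed.

\begin{corollary}\label{simple}
Let $A$ and $B$ be central division algebras such that every prime divisor of $\deg A$ and of $\deg B$ occurs in that degree at least twice, and let $m\geq2$.
The following conditions are equivalent.

\noindent {\rm 1)} $\langle A\rangle=\langle B\rangle$.

\noindent {\rm 2)} $\gSL_m(A)$ and $\gSL_m(B)$ are birational.

\noindent {\rm 3)} $\gSL_1(A)$ and $\gSL_1(B)$ are stably birational.
\end{corollary}

\begin{proof}
If 1) holds, then $\dim A=\dim B$, and 2) follows from Corollaries \ref{samegroup} and \ref{matrix}.
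By Corollary \ref{matrix}, 2) implies 3).
All nonzero primary components of $\langle A\rangle$ and $\langle B\rangle$ are large, so 3) implies 1) by Theorem \ref{main}.
\end{proof}

\begin{example}
Let $A$ and $B$ be division algebras of degree $4$.
The only generators of $\langle A\rangle$ are the classes of $A$ and $A^{\mathrm{op}}$.
Hence the groups $\gSL_1(A)$ and $\gSL_1(B)$ are stably birational if and only if they are isomorphic.
By Theorem \ref{main}, the same holds for any two products of such groups.
\end{example}

\begin{example}
Let $F$ be a nonarchimedean local field, so that $\Br(F)=\mathbb Q/\Z$.
There is exactly one large subgroup of order $p^k$ for every prime $p$ and every $k\geq2$.
The function field of a group \eqref{product} therefore determines, for all such $p$ and $k$, the number of algebras $A_i$ whose index is exactly divisible by $p^k$.
Note that $G(E)/R$ is trivial for every finite extension $E/F$.
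\end{example}

The following corollary should be compared with the relations between the classes of conics found by J.~Koll\'ar in \cite{Kol05}.

\begin{corollary}
Assume that $\operatorname{char}F=0$.
For every large subgroup $C\subset\Br(F)$, let $X_C$ be a smooth projective compactification of $\gSL_1(A_C)$, where $\langle A_C\rangle=C$.
Then the classes $[X_C]$ are algebraically independent over $\Z$ in the Grothendieck ring of $F$-varieties, and even in its quotient by the class of the affine line.
\end{corollary}

\begin{proof}
By \cite{LL03} and \cite{Bit04}, this quotient is the free abelian group on the stable birational classes of smooth projective varieties.
By Theorem \ref{main}, distinct monomials in the $[X_C]$ are distinct elements of this basis.
\end{proof}

\end{document}
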